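\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemm}[defi]{Lemma}
\theoremstyle{definition}
\newtheorem*{clai}{Claim}
\numberwithin{equation}{section}

\title[Eigenvalues, widths, and scalar curvature]{Eigenvalues and widths of three-manifolds under a scalar curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

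\begin{document}

\begin{abstract}
We bound the normalized Laplace eigenvalues and min-max widths of a closed Riemannian $3$-manifold in terms of its Yamabe constant and its topology. In particular, $\lambda_k\vol^{2/3}\leq Ck^{2/3}$ for all metrics of positive scalar curvature on $S^3$, with $C$ universal.
\end{abstract}

\maketitle

\section{Introduction}

This note extends the eigenvalue inequalities of Hersch, Yang--Yau and Korevaar from surfaces to $3$-manifolds:

\begin{theo}\label{theo:main}
There is a universal constant $C$ so that the Laplace eigenvalues $0=\lambda_0<\lambda_1\leq\cdots$ of any closed connected Riemannian $3$-manifold $(M,g)$ satisfy
\[
\lambda_k\vol(M,g)^{\frac23}\leq C\big(1+\beta^{\frac23}+Y_-\big)\,k^{\frac23}.
\]
In particular, $\lambda_k\vol(S^3,g)^{\frac23}\leq Ck^{\frac23}$ whenever $g$ is conformal to a metric of nonnegative scalar curvature on $S^3$.
\end{theo}

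The two invariants on the right are the following.

\begin{defi}
We write $Y_-=\max\{-Y,0\}$, where
\[
Y=\inf_{\xi\neq0}\ \|\xi\|_{L^6}^{-2}\int_M\big(8|\nabla\xi|^2+R\xi^2\big)
\]
is the \emph{Yamabe constant} of $g$ and $R$ is the scalar curvature. We write $\beta$ for the largest number of disjoint, embedded, two-sided spheres or projective planes in $M$ whose union has connected complement.
\end{defi}

H\"older's inequality gives $Y_-\leq\|R_-\|_{L^{3/2}}$. We always have $\beta\leq b_1(M)$, and for orientable $M$, $\beta$ is the number of $S^2\times S^1$ summands in the prime decomposition.

The point of Theorem \ref{theo:main} is that only the \emph{scalar} curvature enters. On a closed orientable surface one has $\lambda_k\area\leq C(1+\operatorname{genus})k$, by Hersch \cite{Hersch} and Yang--Yau \cite{YangYau} for $k=1$ and by Korevaar \cite{Korevaar} in general. Berger \cite{Berger} asked whether $\lambda_1\vol^{2/n}$ is also bounded on a given $n$-manifold. This fails on $S^3$ \cite{Urakawa}, and indeed on every closed manifold of dimension at least three \cite{ColboisDodziuk}. A bound is restored by fixing the conformal class \cite{Korevaar} or by a lower bound for the Ricci curvature \cite{Buser}. These two results were combined as follows:

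\begin{theo}[Hassannezhad \cite{Hassannezhad}]\label{theo:known}
Let $(M^n,g)$ be closed and connected, and let $\mathcal V$ be the infimum of the volumes of the metrics conformal to $g$ with $\Ric\geq-(n-1)$. Then $\lambda_k\vol(M,g)^{\frac2n}\leq C(n)(k+\mathcal V)^{\frac2n}$.
\end{theo}

This leaves open whether a lower bound for the scalar curvature suffices. To our knowledge, the answer was not known even for $\lambda_1$ and metrics of positive scalar curvature on $S^3$. The closest result we know is Munteanu--Wang's sharp bound for the bottom of the spectrum of complete noncompact $3$-manifolds with $R\geq-6$, under topological assumptions \cite{MW:bottom}.

The same question arises for the $k$-widths $\omega_k$ of Gromov, Guth and Marques--Neves (see \cite{Guth,MN:infinite}). These admit no bound in terms of volume alone \cite{PapasogluSwenson}. Glynn-Adey--Liokumovich \cite{GL} bounded them using the volume and $\mathcal V$, and Sabourau \cite{Sabourau} bounded the least area of a closed minimal hypersurface by the volume when $\Ric\geq0$. For $3$-manifolds with $R\geq6$, there are universal area bounds for the connected components of the slices of suitable sweepouts \cite{MN:rigidity,LiokumovichMaximo,LiokumovichWang}, although the width itself can be arbitrarily large \cite{Montezuma}. Our method treats all widths and all conformal classes:

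\begin{theo}\label{theo:widths}
There is a universal constant $C$ so that any closed connected Riemannian $3$-manifold satisfies
\[
\omega_k(M,g)\leq C\big(1+\beta^{\frac23}+Y_-\big)^{\frac12}\,k^{\frac13}\vol(M,g)^{\frac23}
\]
for all $k\geq1$. Whatever its topology, $(M,g)$ contains a closed embedded minimal surface of area at most $C(1+Y_-)^{\frac12}\vol(M,g)^{\frac23}$.
\end{theo}

The second bound in Lemma \ref{lemm:count} adapts the argument by which Chodosh--Mantoulidis \cite{CM} found connected minimal hypersurfaces of large area. They bound the number of components of a hypersurface by examining the regions it cuts out and minimizing area in homology, so that many components force stable minimal hypersurfaces. In that lemma we count the components of the level sets of a quotient of two Green's functions. The count bounds their Euler characteristic, through which the scalar curvature controls the conformally invariant energy of the logarithm of the quotient.

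To state the outcome, let $\cA\in(0,\infty]$ be the infimum of the areas of the connected closed embedded stable minimal surfaces in $(M,g)$ that are nonzero in $H_2(M;\ZZ_2)$. Set
\[
\Theta=1+Y_-^{3/2}+\min\big\{\beta,\ \cA^{-3/2}\vol(M,g)\big\}.
\]
We will deduce Theorems \ref{theo:main} and \ref{theo:widths} from a separation result:

\begin{theo}\label{theo:separation}
There are universal constants $c,C>0$ with the following property. For any Borel set $D$ of positive volume in a closed connected Riemannian $3$-manifold $(M,g)$, there is a Lipschitz function $u:M\to[0,1]$, smooth on $\{0<u<1\}$, so that
\begin{enumerate}
\item both $D\cap\{u=0\}$ and $D\cap\{u=1\}$ have volume at least $c\vol(D)$, and
\item $\int_M|\nabla u|^3\leq C\Theta$.
\end{enumerate}
\end{theo}

We obtain the bounds for $\lambda_k$ and $\omega_k$ with $1+\beta^{2/3}+Y_-$ replaced by $\Theta^{2/3}$, which is no larger. There is thus a dichotomy: either $(M,g)$ contains a stable minimal surface of area less than $\vol(M,g)^{2/3}$, or both bounds hold without the term involving $\beta$.

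None of the three exponents on the right in Theorem \ref{theo:main} can be lowered. For $k$ this is Weyl's law. Congruence covers of a closed arithmetic hyperbolic $3$-manifold have $\beta=0$, $Y_-=6\vol^{2/3}$, and $\lambda_1$ bounded below. Joining $N$ unit spheres by identical Gromov--Lawson necks along a $3$-regular expander graph gives metrics with $R>0$, with $\beta$ and $\vol$ comparable to $N$, and with $\lambda_1$ bounded below. We do not know whether the product $k\Theta$ in our estimates can be replaced by $k+\Theta$, in analogy with Theorem \ref{theo:known}.

\subsection{Acknowledgments}

Besides \cite{CM}, we draw on the following sources. Lemma \ref{lemm:energy} rests on Stern's level set formula \cite{Stern}. It is a conformal, two-pole version of the Green's function estimate of Munteanu--Wang \cite{MW:comparison}, with the conformal blow-up taken from Schoen \cite{Schoen}. Spherical components of level sets are counted topologically by Hirsch--Kazaras--Khuri--Zhang \cite[\S6]{HKKZ}. The use of disjointly supported functions of bounded conformal energy goes back to \cite{Korevaar} and Grigor'yan--Netrusov--Yau \cite{GNY}. The passage from repeated cuts to sweepouts follows \cite{Guth,MN:infinite,GL}. The main new step, Lemmas \ref{lemm:potential} and \ref{lemm:spread}, replaces the covering property of metric balls for which Ricci bounds are used in \cite{Korevaar,Hassannezhad,GL}.

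\section{Proof of Theorem \ref{theo:separation}}

Write $g=e^{2\gamma}\bar g$, where $\bar g$ has unit volume and scalar curvature $R\geq-Y_-$. If $Y<0$, we take the Yamabe metric \cite{Trudinger}. If $Y\geq0$, we use the first eigenfunction of the conformal Laplacian. In this section all quantities refer to $\bar g$ unless we say otherwise, but $\cA$ and $\Theta$ remain those of $g$. The letter $L$ denotes finite constants that need not be universal.

Call a function $V$ \emph{admissible} if it is smooth, $V\geq0$, and $\|V\|_{L^{3/2}}\leq\Theta^{2/3}$. Given such a $V$, set
\[
Q=1+\tfrac18(R+Y_-)+V\geq1,
\]
and let $G$ be the Green's function of $-\Delta+Q$. It is positive, symmetric and smooth off the diagonal. With $d$ the distance, it satisfies $G\sim(4\pi d)^{-1}$ near the diagonal and $|\nabla G|\leq Ld^{-2}$. We write
\[
G_p=G(p,\cdot),\qquad\varphi_p=\log G_p,\qquad v_{pq}=\varphi_p-\varphi_q\quad(p\neq q).
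\]
Away from $p$ we have $\Delta\varphi_p+|\nabla\varphi_p|^2=Q$ and $|\nabla\varphi_p|\leq L\,d(p,\cdot)^{-1}$. Integrating by parts outside a shrinking ball about $p$ gives
\begin{equation}\label{eq:weak}
\int_M\big(|\nabla\varphi_p|^2\xi-\langle\nabla\varphi_p,\nabla\xi\rangle\big)=\int_MQ\xi\qquad\text{for all Lipschitz }\xi.
\end{equation}

For $p\neq q$, the function $U=G_p/G_q=e^{v_{pq}}$ is a proper map $M\setminus\{p,q\}\to(0,\infty)$ and solves $\Div(G_q^2\nabla U)=0$. It is therefore harmonic for the metric $h=G_q^4\bar g$, whose scalar curvature is
\begin{equation}\label{eq:Rh}
R_h=G_q^{-5}(-8\Delta G_q+RG_q)=-(8+Y_-+8V)\,G_q^{-4}.
\end{equation}

\begin{lemm}\label{lemm:count}
If $s$ is a regular value of $v_{pq}$, then $\Sigma_s=\{v_{pq}=s\}$ satisfies
\[
\chi(\Sigma_s)\leq2+2\min\big\{\beta,\ \cA^{-1}\area_g(\Sigma_s)\big\}.
\]
\end{lemm}

\begin{proof}
By the maximum principle for $U$, every component of $\{v_{pq}>s\}$ accumulates at $p$. This set contains a punctured ball about $p$, so it is connected. Likewise, $\{v_{pq}<s\}$ is connected. The components $S_1,\dots,S_j$ of $\Sigma_s$ are closed and two-sided, and each is adjacent to both regions. Hence removing any proper subfamily of them leaves $M$ connected.

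It follows that at most $\beta+1$ of the $S_i$ have positive Euler characteristic, so $\chi(\Sigma_s)\leq2+2\beta$. The other bound is clear if $j=1$. If $j\geq2$, then each $S_i$ is non-separating, and so is nonzero in $H_2(M;\ZZ_2)$. A minimizer of $g$-area in its class is a smooth closed embedded stable minimal surface, and one of its components is homologically nontrivial. Thus $\area_g(S_i)\geq\cA$ for every $i$, and $\chi(\Sigma_s)\leq2j\leq2\cA^{-1}\area_g(\Sigma_s)$.
\end{proof}

\begin{lemm}\label{lemm:energy}
For every admissible $V$, all $p\neq q$, and every interval $I\subset\RR$,
\[
\int_{\{v_{pq}\in I\}}|\nabla v_{pq}|^3\leq104\,\Theta\,|I|.
\]
\end{lemm}

\begin{proof}
Write $v=v_{pq}$ and $f(s)=\int_{\Sigma_s}|\nabla v|^2$. By the coarea formula, we must show that $f\leq104\,\Theta$ almost everywhere. Note that $f$ is unchanged by conformal changes of the metric.

If the minimum in the definition of $\Theta$ equals $\beta$, set $m=1+\beta$ and $\rho=0$. Otherwise, set $m=1$ and $\rho=\cA^{-1}e^{2\gamma}$. In both cases $m\leq\Theta$ and $\int_M\rho^{3/2}\leq\Theta$, and Lemma \ref{lemm:count} gives $\chi(\Sigma_s)\leq2m+2\int_{\Sigma_s}\rho$. Put
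\[
b=\tfrac12(8+Y_-+8V)+4\pi\rho,\qquad B(s)=4\pi m+\int_{\Sigma_s}b.
\]
Then $\|b\|_{L^{3/2}}\leq22\,\Theta^{2/3}$.

\begin{clai}
In the sense of distributions on $\RR$, we have $f-f''\leq B$.
\end{clai}

\begin{proof}[Proof of the claim]
We compute in the metric $h$. Where $\nabla U\neq0$, let $\nu=\nabla U/|\nabla U|$ and $U_{\nu\nu}=\nabla^2U(\nu,\nu)$, and let $K$ be the Gauss curvature of the level set. The Bochner formula and the traced Gauss equation give Stern's identity \cite{Stern}
\[
\frac{\Delta|\nabla U|}{|\nabla U|}=\frac{|\nabla^2U|^2}{2|\nabla U|^2}+\frac{R_h}2-K.
\]
Since $\nabla^2U$ is trace-free, $|\nabla^2U|^2\geq\frac32U_{\nu\nu}^2$. Completing a square, we find
\[
\frac{|\nabla^2U|^2}{2|\nabla U|^2}\geq\frac34\frac{U_{\nu\nu}^2}{|\nabla U|^2}\geq\frac{3U_{\nu\nu}}U-\frac{3|\nabla U|^2}{U^2}.
\]
Set $F(t)=\int_{\{U=t\}}|\nabla U|^2$ and $F_1(t)=\int_{\{U=t\}}U_{\nu\nu}$. Both are locally integrable by the coarea formula. As $\Div(|\nabla U|\nabla U)=|\nabla U|U_{\nu\nu}$, we have $F_1=F'$ in the sense of distributions. By \eqref{eq:Rh} and Gauss--Bonnet, every regular value $t$ satisfies
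\begin{equation}\label{eq:level}
\int_{\{U=t\}}\frac{\Delta|\nabla U|}{|\nabla U|}\geq\frac{3F_1(t)}t-\frac{3F(t)}{t^2}-B(\log t)=:F_2(t),
\end{equation}
and $F_2$ is locally integrable.

To pass through the critical values, fix $0\leq\eta\in C_c^\infty(0,\infty)$ and set $J_\delta=(|\nabla U|^2+\delta)^{1/2}$. On the compact set $U^{-1}(\supp\eta)$, the Bochner formula gives
\[
\Delta J_\delta\geq J_\delta^{-1}\Ric(\nabla U,\nabla U)\geq-L|\nabla U|,
\]
with $L$ independent of $\delta$. By Sard's theorem, the critical values in $\supp\eta$ form a compact null set. Let $O$ be an open neighborhood of it. As $\delta\to0$, we have $\Delta J_\delta\to\Delta|\nabla U|$ uniformly on $U^{-1}(\supp\eta\setminus O)$. Using $\Delta(\eta(U))=\eta''(U)|\nabla U|^2$, the coarea formula and \eqref{eq:level}, we get
\[
\int\eta''F\,dt=\lim_{\delta\to0}\int\eta(U)\Delta J_\delta\geq\int_{(0,\infty)\setminus O}\eta F_2\,dt-L\int_O\eta(t)\area_h(\{U=t\})\,dt.
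\]
Shrinking $O$ shows that $F''\geq F_2$. Finally, $F(t)=t^2f(\log t)$, so
\[
F''-3t^{-1}F'+3t^{-2}F=(f''-f)(\log t),
\]
and the claim follows.
\end{proof}

Near each pole, $|v|=-\log d+O(1)$ and $|\nabla v|\leq Ld^{-1}$, where $d$ is the distance to that pole. Hence the integrals of $f$ and of $B$ over intervals of unit length are uniformly bounded. We may therefore test the claim against $\xi=\frac12e^{-|\cdot|}*\eta$ for any $0\leq\eta\in C_c^\infty(\RR)$. Since $\xi-\xi''=\eta$, this gives $f\leq\frac12e^{-|\cdot|}*B$ almost everywhere. That is,
\[
f(s)\leq4\pi m+\frac12\int_Me^{-|v-s|}\,b\,|\nabla v|\leq4\pi m+\frac12\|b\|_{L^{3/2}}\Big(\int_\RR e^{-3|r-s|}f(r)\,dr\Big)^{\frac13}.
\]
So $f^*=\operatorname{ess\,sup}f$ is finite, and $f^*\leq4\pi m+\frac12\|b\|_{L^{3/2}}(f^*)^{1/3}$. We conclude that $f^*\leq\max\{8\pi m,\|b\|_{L^{3/2}}^{3/2}\}\leq104\,\Theta$.
\end{proof}

From now on, $\mu$ is a probability measure on $M$ with bounded density. We write $\EE$ for the average over independent points $p,q$ with law $\mu$. We seek a function $v_{xy}$ that is not nearly constant with respect to $\mu$, and this requires a good choice of $V$. For admissible $V$, set
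\[
w_V=\EE\,\varphi_p,\qquad W_V=e^{w_V}.
\]
By the bounds on $G$, the function $w_V$ is Lipschitz and $\nabla w_V=\EE\,\nabla\varphi_p$.

\begin{lemm}\label{lemm:potential}
There is an admissible $V$ with $\int_MVW_V^2>\frac12\Theta^{2/3}\|W_V\|_{L^6}^2$.
\end{lemm}

\begin{proof}
We reduce this to Brouwer's fixed point theorem by means of a compactness property.

\begin{clai}
The closure $\mathcal W$ of $\{W_V:V\text{ admissible}\}$ in $L^6(M)$ is compact and does not contain $0$.
\end{clai}

\begin{proof}[Proof of the claim]
Here $L$ may depend on $g$ and $\mu$, but not on $V$. Let $Q^0$, $G^0$ and $w_0$ correspond to $V=0$. The maximum principle gives $G\leq G^0$, so $w_V\leq w_0\leq L$. Taking $\xi=1$ in \eqref{eq:weak}, we find
\[
\int_M|\nabla w_V|^2\leq\EE\int_M|\nabla\varphi_p|^2=\int_MQ\leq L.
\]
Next we bound the mean of $w_V$ from below. The function $\theta_p=\log(G^0_p/G_p)$ is nonnegative and tends to $0$ at $p$. Away from $p$, a direct computation gives
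\[
(-\Delta+Q^0)(G^0_p\theta_p)=G^0_p\big(V-|\nabla\theta_p|^2\big)\leq VG^0_p.
\]
Let $z_p(x)=\int_MG^0(x,y)V(y)G^0_p(y)\,dy$. For $\delta>0$, the function $G^0_p\theta_p-z_p-\delta G^0_p$ is a subsolution for $-\Delta+Q^0$ on $M\setminus\{p\}$ and tends to $-\infty$ at $p$, so it is nonpositive. Thus $G^0_p\theta_p\leq z_p$.

Now $G^0$ has a positive lower bound, and $\int_MG^0_y\leq\int_MQ^0G^0_y=1$ for every $y$. Since $\mu$ has bounded density,
\[
\int_M(w_0-w_V)=\EE\int_M\theta_p\leq L\,\EE\int_Mz_p\leq L\,\EE\int_MVG^0_p\leq L\int_MV\leq L.
\]
The functions $w_V$ are therefore bounded in $W^{1,2}$ and uniformly bounded above. Any sequence of them has a subsequence converging almost everywhere to a finite limit $w$. By dominated convergence, the exponentials converge in $L^6$ to $e^w\neq0$.
\end{proof}

Let $W\in\mathcal W$. By the duality of $L^3$ and $L^{3/2}$ and the density of smooth functions, some admissible $V$ satisfies $\int_MVW^2>\frac12\Theta^{2/3}\|W\|_{L^6}^2$. This condition is open in $W$. By the claim, there are admissible $V_1,\dots,V_N$ so that each $W\in\mathcal W$ satisfies it for at least one $V_i$.

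For $t=(t_1,\dots,t_N)$ in the standard simplex, $V(t)=\sum t_iV_i$ is admissible. Its Green's function depends continuously on $t$ off the diagonal, and lies between the Green's functions for the potentials $0$ and $\sum V_i$. By dominated convergence, $t\mapsto W_{V(t)}$ is continuous into $L^6$. Hence the functions
\[
a_i(t)=\Big(\int_MV_iW_{V(t)}^2-\tfrac12\Theta^{2/3}\|W_{V(t)}\|_{L^6}^2\Big)_+
\]
are continuous and have positive sum. Brouwer's theorem gives $t$ with $t_i=a_i(t)/\sum_ja_j(t)$ for all $i$. Then $a_i(t)>0$ whenever $t_i>0$, so $V=V(t)$ has the required property.
\end{proof}

\begin{lemm}\label{lemm:spread}
Let $V$ be as in Lemma \ref{lemm:potential} and let $\eps=10^{-5}$. Then there are points $x\neq y$ with
\[
(\mu\times\mu)\big\{(p,q):|v_{xy}(p)-v_{xy}(q)|>\eps\big\}>\eps^2.
\]
\end{lemm}

\begin{proof}
Suppose not. Fix $y\in M$ and set $\hat v_{pq}=v_{pq}-v_{pq}(y)$, which is defined for almost every $(p,q)$. The symmetry of $G$ gives $\hat v_{pq}(x)=v_{xy}(p)-v_{xy}(q)$. Thus
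\begin{equation}\label{eq:concentrated}
(\mu\times\mu)\big\{(p,q):|\hat v_{pq}(x)|>\eps\big\}\leq\eps^2\qquad\text{for every }x\neq y.
\end{equation}
Write $w=w_V$ and $W=W_V$, and set
\[
Z_p=\nabla\varphi_p-\nabla w,\qquad\sigma=\EE|Z_p|^2.
\]
Then $\EE Z_p=0$ and $\nabla v_{pq}=Z_p-Z_q$. Since $|Z_p|\leq L\,d(p,\cdot)^{-1}$ and $\mu$ has bounded density, $\sigma$ is bounded, which justifies the uses of Fubini's theorem below. We will estimate $\int_M\sigma W^2$ from both sides.

Averaging \eqref{eq:weak} over $p$ gives
\begin{equation}\label{eq:averaged}
\int_M\big((|\nabla w|^2+\sigma)\xi-\langle\nabla w,\nabla\xi\rangle\big)=\int_MQ\xi.
\end{equation}
Take $\xi=W^2$. Since $Q\geq V$, Lemma \ref{lemm:potential} yields
\begin{equation}\label{eq:lower}
\int_M\sigma W^2=\int_M\big(|\nabla W|^2+QW^2\big)>\tfrac12\Theta^{2/3}\|W\|_{L^6}^2.
\end{equation}

For the upper bound, fix a smooth even function $\zeta:\RR\to[0,1]$, supported in $[-3,3]$, with $\zeta=1$ on $[-1,1]$ and $|\zeta'|\leq1$. Below, $\zeta$ and $\zeta'$ are evaluated at $\hat v_{pq}$. The function $\xi=W^2\zeta$ is Lipschitz, as it vanishes near $p$ and $q$. Subtracting \eqref{eq:averaged} from \eqref{eq:weak} for this $\xi$, we obtain
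\begin{equation}\label{eq:identity}
\int_M\sigma W^2\zeta=\int_MW^2\big(\zeta|Z_p|^2-\zeta'\langle Z_p,\nabla v_{pq}\rangle\big).
\end{equation}
We average the three terms over $(p,q)$ at a fixed point $x\neq y$. By \eqref{eq:concentrated}, $\EE\zeta\geq1-\eps^2$. Since $\EE\langle Z_p,Z_q\rangle=0$, the Cauchy--Schwarz inequality and \eqref{eq:concentrated} give
\[
\EE\big[\zeta\langle Z_p,Z_q\rangle\big]=-\EE\big[(1-\zeta)\langle Z_p,Z_q\rangle\big]\leq\eps\,\EE\big[|Z_p|^2|Z_q|^2\big]^{\frac12}=\eps\sigma.
\]
As $\zeta(\hat v_{pq})$ is symmetric in $p$ and $q$, it follows that
\[
\EE\big[\zeta|Z_p|^2\big]=\tfrac12\EE\big[\zeta|\nabla v_{pq}|^2\big]+\EE\big[\zeta\langle Z_p,Z_q\rangle\big]\leq\tfrac12\EE\big[\zeta|\nabla v_{pq}|^2\big]+\eps\sigma.
\]
For the last term,
\[
\EE\big|\zeta'\langle Z_p,\nabla v_{pq}\rangle\big|\leq\tfrac14\sigma+\EE\big[(\zeta')^2|\nabla v_{pq}|^2\big].
\]
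We insert these estimates in the average of \eqref{eq:identity}. Since $1-\eps^2-\eps-\frac14\geq\frac12$, we get
\begin{equation}\label{eq:truncated}
\int_M\sigma W^2\leq3\,\EE\int_{\{|\hat v_{pq}|\leq3\}}W^2|\nabla v_{pq}|^2.
\end{equation}

Now split the domain of integration at $|\hat v_{pq}|=\eps$, and apply H\"older's inequality in the variables $(p,q,x)$ together with Lemma \ref{lemm:energy}. The first part involves a short interval of levels:
\[
\EE\int_{\{|\hat v_{pq}|\leq\eps\}}W^2|\nabla v_{pq}|^2\leq\Big(\int_MW^6\Big)^{\frac13}(2\eps\cdot104\,\Theta)^{\frac23}.
\]
The second part has small probability at each $x$, by \eqref{eq:concentrated}:
\[
\EE\int_{\{\eps<|\hat v_{pq}|\leq3\}}W^2|\nabla v_{pq}|^2\leq\Big(\eps^2\int_MW^6\Big)^{\frac13}(6\cdot104\,\Theta)^{\frac23}.
\]
With \eqref{eq:truncated}, these give $\int_M\sigma W^2\leq15\,(104\,\eps)^{2/3}\,\Theta^{2/3}\|W\|_{L^6}^2$. This contradicts \eqref{eq:lower}, because $15\,(104\,\eps)^{2/3}<\frac12$.
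\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:separation}]
Let $\mu$ be the normalized restriction to $D$ of the volume measure of $g$, and let $v=v_{xy}$ be given by Lemma \ref{lemm:spread}. Set $c=\eps^2/4$ and choose $a\leq a'$ with
\[
\mu\{v<a\}\leq c\leq\mu\{v\leq a\},\qquad\mu\{v>a'\}\leq c\leq\mu\{v\geq a'\}.
\]
Outside a set of pairs $(p,q)$ of measure at most $4c=\eps^2$, both $v(p)$ and $v(q)$ lie in $[a,a']$. Lemma \ref{lemm:spread} therefore forces $a'-a>\eps$. The function
\[
u=\min\big\{1,\ \eps^{-1}(v-a)_+\big\}
\]
is constant near $x$ and near $y$, so it is Lipschitz on $M$. It is smooth on $\{0<u<1\}$ and satisfies (1). By Lemma \ref{lemm:energy}, $\int_M|\nabla u|^3\leq104\,\eps^{-2}\Theta$. This integral is the same for $g$ as for $\bar g$, which proves (2).
\end{proof}

\section{Proofs of Theorems \ref{theo:main} and \ref{theo:widths}}

We return to the metric $g$ and write $|D|$ for the volume of $D$. All statements are scale invariant, so we assume $|M|=1$. The constant $c$ is that of Theorem \ref{theo:separation}, and $C$ denotes universal constants.

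\begin{lemm}\label{lemm:tree}
Let $\mathcal D$ be a countable family of Borel subsets of $M$, any two of which are disjoint or nested. Suppose that $|D'|\leq(1-c)|D|$ whenever $D'\subsetneq D$ are in $\mathcal D$. Then for $\alpha,\tau>0$,
\[
\sum_{D\in\mathcal D,\ |D|>\tau}|D|^{1-\alpha}\leq C_\alpha\tau^{-\alpha},\qquad\text{where }C_\alpha=\frac1{1-(1-c)^\alpha}.
\]
\end{lemm}

\begin{proof}
The sets in the sum that contain a given point form a chain. Along this chain, $\sum|D|^{-\alpha}\leq C_\alpha\tau^{-\alpha}$ by comparison with a geometric series. Now integrate over $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Fix $k\geq1$ and set $\tau=1/(4k+4)$. We build a binary tree of pairs $(D,\psi)$, where $\psi:M\to[0,1]$ is Lipschitz and equals $1$ on the Borel set $D$. The root is $(M,1)$, and a pair with $|D|\leq\tau$ is a leaf.

If $|D|>\tau$, let $u$ be given by Theorem \ref{theo:separation} and set
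\[
n=n_D=\big\lceil2C_{1/6}(|D|/\tau)^{1/6}\big\rceil.
\]
For some $a\in\{0,\frac1n,\dots,\frac{n-1}n\}$, the set $D\cap\{a<u<a+\frac1n\}$ has volume at most $|D|/n$. We discard this set and define the two children of $(D,\psi)$ by
\begin{align*}
D_0&=D\cap\{u\leq a\},&\psi_0&=\min\big\{\psi,\ (1-2n(u-a))_+\big\},\\
D_1&=D\cap\{u\geq a+\tfrac1n\},&\psi_1&=\min\big\{\psi,\ (2n(u-a)-1)_+\big\}.
\end{align*}
Then $c|D|\leq|D_i|\leq(1-c)|D|$, so the tree is finite. The sets $\{\psi_0>0\}$ and $\{\psi_1>0\}$ are disjoint subsets of $\{\psi>0\}$, and $|\nabla\psi_i|\leq\max\{|\nabla\psi|,2n|\nabla u|\}$ almost everywhere. Hence
\begin{equation}\label{eq:children}
\int_M|\nabla\psi_0|^3+\int_M|\nabla\psi_1|^3\leq\int_M|\nabla\psi|^3+Cn_D^3\Theta.
\end{equation}

Let $(E_1,\Psi_1),\dots,(E_N,\Psi_N)$ be the leaves. They satisfy $c\tau\leq|E_i|\leq\tau$, and the sets $\{\Psi_i>0\}$ are pairwise disjoint. By Lemma \ref{lemm:tree}, the total discarded volume is at most
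\[
\sum_{|D|>\tau}\frac{|D|}{n_D}\leq\frac{\tau^{1/6}}{2C_{1/6}}\sum_{|D|>\tau}|D|^{5/6}\leq\frac12.
\]
Thus $N\geq1/(2\tau)=2k+2$. By \eqref{eq:children} and Lemma \ref{lemm:tree},
\[
\sum_{i=1}^N\int_M|\nabla\Psi_i|^3\leq C\Theta\,\tau^{-1/2}\sum_{|D|>\tau}|D|^{1/2}\leq\frac{C\Theta}\tau.
\]
Disjointness and H\"older's inequality now give $\sum_i\int_M|\nabla\Psi_i|^2\leq C(\Theta/\tau)^{2/3}$. So at least $N/2\geq k+1$ of the $\Psi_i$ satisfy
\[
\int_M|\nabla\Psi_i|^2\leq C\tau(\Theta/\tau)^{2/3}\leq C(k\Theta)^{2/3}\int_M\Psi_i^2.
\]
These functions are orthogonal both in $L^2$ and for the Dirichlet form. The variational characterization of eigenvalues gives $\lambda_k\leq C(k\Theta)^{2/3}$, and $\Theta^{2/3}\leq1+\beta^{2/3}+Y_-$.
\end{proof}

For the last proof we use the definition of $\omega_k$ from \cite{MN:infinite}. Let $\bar\lambda$ be the generator of the first $\ZZ_2$-cohomology of the space of mod $2$ boundaries in $M$, with the flat topology. It is nonzero on a loop exactly when the loop lifts to a path from a set to its complement. A continuous map $\Phi$ from a finite complex to this space is a \emph{$k$-sweepout} if $\Phi^*\bar\lambda^k\neq0$. It has \emph{no concentration of mass} if the mass of its slices in balls of radius $r$ tends to $0$ uniformly as $r\to0$. The width $\omega_k$ is the infimum, over all such maps, of the supremum of the masses of the slices.

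\begin{proof}[Proof of Theorem \ref{theo:widths}]
Let $D$ be a Borel set of positive volume, and let $u$ be given by Theorem \ref{theo:separation}. By the coarea formula and Sard's theorem, there is a regular value $s\in(0,1)$ for which $S_D=D\cap\{u=s\}$ satisfies
\begin{equation}\label{eq:cut}
\cH^2(S_D)\leq\int_D|\nabla u|\leq C\Theta^{1/3}|D|^{2/3}.
\end{equation}
Call $D\cap\{u\leq s\}$ and $D\cap\{u>s\}$ the left and right children of $D$. Each has volume between $c|D|$ and $(1-c)|D|$. Starting from $M$ and repeating indefinitely, we obtain an infinite binary tree of sets. For $\tau>0$, the set $\Gamma_\tau=\bigcup_{|D|>\tau}S_D$ lies in finitely many smooth closed surfaces. By \eqref{eq:cut} and Lemma \ref{lemm:tree},
\begin{equation}\label{eq:skeleton}
\cH^2(\Gamma_\tau)\leq C\Theta^{1/3}\tau^{-1/3}.
\end{equation}

Assign to each $D$ in the tree a closed interval $I_D$ of length $|D|$, so that $I_M=[0,1]$ and the intervals of the left and right children subdivide $I_D$ in that order. For $x\in M$, let $T(x)$ be the unique point common to all $I_D$ with $x\in D$. Then $T$ pushes the volume measure forward to Lebesgue measure on $[0,1]$.

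Given $t\in[0,1]$, choose a branch $M=D^0\supset D^1\supset\cdots$ with $t\in I_{D^j}$ for all $j$. Let $\Omega^j$ be the union of the sets of generation $j$ to the left of $D^j$. Then $\Omega^j\to\{T<t\}$ in $L^1$. An interior point of $D^i$ that is not in $S_{D^i}$ is interior to one of the children of $D^i$. By induction, the topological boundary of $\Omega^j$ therefore lies in $\bigcup_{i<j}S_{D^i}$. By \eqref{eq:cut}, the sets $S_{D^i}$ with $|D^i|\leq\tau$ have total area at most $C\Theta^{1/3}\tau^{2/3}$.

For a nonzero polynomial $P$ of degree at most $k$, set $\Omega_P=\{P\circ T<0\}$. Up to null sets and taking the complement, $\Omega_P$ is the symmetric difference of at most $k$ sets of the form $\{T<t\}$. By the previous paragraph and the lower semicontinuity of perimeter,
\begin{equation}\label{eq:perimeter}
\Per(\Omega_P;O)\leq\cH^2(O\cap\Gamma_\tau)+Ck\,\Theta^{1/3}\tau^{2/3}
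\end{equation}
for every open $O\subset M$ and every $\tau>0$.

The map $P\mapsto\Omega_P$ is continuous in $L^1$, and $\Omega_{-P}$ is the complement of $\Omega_P$ up to a null set. Thus $\Phi([P])=\partial\Omega_P$ is a continuous map on $\mathbf{RP}^k$ with $\Phi^*\bar\lambda\neq0$, and so it is a $k$-sweepout. Applying \eqref{eq:perimeter} to balls, first choosing $\tau$ small and then the radius, shows that $\Phi$ has no concentration of mass. Taking $O=M$ and $\tau=1/k$, and using \eqref{eq:skeleton}, we conclude that
\[
\omega_k\leq C(k\Theta)^{1/3}.
\]
This proves the first assertion.

If $\cA<1$, then $(M,g)$ contains a closed embedded stable minimal surface of area less than $1$, and the second assertion holds. Otherwise $\Theta\leq2+Y_-^{3/2}$, so $\omega_1\leq C(1+Y_-)^{1/2}$. By Almgren--Pitts theory \cite{Pitts}, in the form stated in \cite{Li}, $\omega_1$ is the mass of a nonzero stationary integral varifold whose support is a smooth closed embedded minimal surface. That surface has area at most $\omega_1$.
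\end{proof}

\end{document}
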